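# Optimal $C^{1,1}$ regularity for degenerate Hessian equations on almost Hermitian manifolds with arbitrary boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Dirichlet problem for concave, possibly degenerate, complex Hessian type equations on any compact almost Hermitian manifold with smooth boundary, assuming an admissible subsolution. The solution is $C^{1,1}$ up to the boundary. There is no condition on the Levi form, no growth condition on the operator, and no structure condition on the linear gradient terms. The regularity of the solution and the required regularity $C^{3,1}$ of the boundary data are both optimal.

## 1. Introduction

### 1.1 The problem

Let $(M,J,g)$ be a compact connected almost Hermitian manifold of real dimension $2n\ge4$, with smooth boundary $\partial M\neq\emptyset$. The boundary is regarded as part of $M$. Let $\Gamma\subsetneq\mathbb R^n$ be an open symmetric convex cone containing the positive orthant $\Gamma_n$. Let $f\in C^\infty(\Gamma)$ be symmetric, with
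$$\partial f/\partial\lambda_i>0,\qquad f\text{ concave}.\tag{1.1}$$
Put $f_\partial=\sup_{\mu\in\partial\Gamma}\limsup_{\lambda\to\mu}f(\lambda)$.

For a real symmetric 2-tensor $G$, let $\lambda(G)\in\mathbb R^n$ be the eigenvalues of its Hermitian part $\frac12(G+G(J\cdot,J\cdot))$. Set $\mathcal U=\{G:\lambda(G)\in\Gamma\}$ and $F(G)=f(\lambda(G))$. Then $\mathcal U$ is convex and $F$ is smooth, concave and increasing on it [CNS]. Moreover $\operatorname{tr}G>0$ on $\mathcal U$. We study
$$F(G[u])=\psi\ \text{ in }M,\qquad u=\varphi\ \text{ on }\partial M,\qquad G[u]=\chi+\nabla^2u+Z(\nabla u).\tag{1.2}$$
Here $\chi$ is a smooth symmetric tensor and $Z:TM\to\operatorname{Sym}^2T^*M$ is any smooth linear bundle map. A function $u\in C^2(M)$ is *admissible* if $G[u]\in\mathcal U$ on $M$. An *admissible subsolution* is an admissible $\underline u$ with $F(G[\underline u])\ge\psi$ and $\underline u|_{\partial M}=\varphi$.

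The tensor $\sqrt{-1}\partial\bar\partial u(\cdot,J\cdot)$ differs from the Hermitian part of $\nabla^2u$ by a term linear in $\nabla u$. So (1.2) includes Yuan's equation [Y1]
$$f\big(\lambda(\tilde\chi+\sqrt{-1}\partial\bar\partial u+\sqrt{-1}(\partial u\wedge\bar\eta+\eta\wedge\bar\partial u))\big)=\psi .\tag{1.3}$$
After composing $f$ with $\lambda\mapsto(\sum_{j\ne i}\lambda_j)_i$, it also includes the $(n-1)$-plurisubharmonic equations of [Y1], among them the Gauduchon equation.

### 1.2 Previous results

Yuan [Y1] solved the Dirichlet problem for (1.3) on Hermitian manifolds. Besides a subsolution, he assumed $\lim_{t\to\infty}f(t\lambda)=\sup f$ on $\Gamma$, and that the Levi eigenvalues of $\partial M$ satisfy
$$(-\kappa_1,\dots,-\kappa_{n-1})\in\overline{\Gamma}_\infty ,\tag{1.4}$$
where $\Gamma_\infty$ is the projection of $\Gamma$ to $\mathbb R^{n-1}$. In the degenerate case $\inf\psi=f_\partial$, he obtained a solution with bounded Laplacian. For the Monge–Ampère equation, (1.4) means that $\partial M$ is weakly pseudoconcave.

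The other relevant results known to me are the following.

* **Nondegenerate equations.** Arbitrary boundaries were treated by Collins–Picard [CP] for the $k$-Hessian equation. Yuan [Y2, Y3, Y4] treated the Gauduchon equation, and general $f$ without gradient terms under an unboundedness condition as $\lambda_n\to\infty$. These estimates depend on $\inf\psi-f_\partial>0$.
* **Degenerate equations with general $f$.** The Laplacian bounds in [Y3, Y4] still restrict the boundary. So does the Riemannian result [Y5]. Cones of type 2, for which the restriction is vacuous, are treated in [Y6].
* **$C^{1,1}$ regularity up to the boundary.** For the complex Monge–Ampère equation, this is known on strictly pseudoconvex domains (Krylov [K1]), on certain ring domains (P. Guan [GP]), and for weakly pseudoconcave boundary (Chu–Tosatti–Weinkove [CTW], Chu [C]). For real Hessian equations it is known on Euclidean domains with a strict convexity condition adapted to the cone (Krylov [K2], Ivochkina–Trudinger–Wang [ITW]). For the homogeneous real Monge–Ampère equation it is known on general domains (B. Guan [GB]).
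* **Real Hessian estimates on closed manifolds.** These are due to Chu–McCleerey [CM], Chu–Huang–Zhang [CHZ] and, for gradient terms with special structure, Huang–Zhang [HZ]. They do not provide boundary estimates.

### 1.3 New results

**Theorem 1.** *Assume (1.1). Let $\varphi\in C^{3,1}(\partial M)$ and $\psi\in C^{1,1}(M)$. Suppose that (1.2) has an admissible subsolution $\underline u\in C^{2,\alpha}(M)$ for some $\alpha\in(0,1)$.*

*(a) If $\varphi,\psi$ are smooth and $\inf\psi>f_\partial$, then (1.2) has a unique smooth admissible solution. It satisfies $\|u\|_{C^2(M)}\le C$, where $C$ depends only on $(M,J,g,f,\chi,Z)$, $\underline u$ and a bound for $\|\psi\|_{C^2}$. In particular, $C$ does not depend on $\inf\psi-f_\partial$.*

*(b) If $f$ extends continuously to $\overline\Gamma$ and $\psi\ge f_\partial$, then there is a unique $u\in C^{1,1}(M)$ with $u|_{\partial M}=\varphi$ such that $G[u]\in\overline{\mathcal U}$ and $F(G[u])=\psi$ almost everywhere.*

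Compared with [Y1], this removes the Levi condition (1.4), the growth condition on $f$, the special form of the gradient terms and the integrability of $J$. It also replaces the Laplacian bound by a bound on the full real Hessian. To my knowledge, (b) is new even for the homogeneous complex Monge–Ampère equation on a Kähler manifold with general boundary. Part (a) removes the unboundedness condition of [Y2, Y3, Y4]. The Riemannian analogue also holds (Section 9).

**Sharpness.** Two classical examples for the homogeneous Monge–Ampère equation on the unit ball of $\mathbb C^2$ show that (b) is optimal. There every $C^{2,\alpha}$ datum has an admissible subsolution, and the continuous plurisubharmonic solution is unique.

* The Gamelin–Sibony solution $\max(0,|z_1|^2-\frac12,|z_2|^2-\frac12)^2$ has smooth boundary values and is not $C^2$.
* For $\frac32<\beta<2$, the solution $(1-\operatorname{Re}z_1)^\beta$ has boundary values in $C^{3,2\beta-3}$ and unbounded Laplacian.

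Under (1.4), Yuan's Laplacian bound needs only $C^{2,1}$ data. Theorem 1 does not contain that low-regularity statement, which by the second example is false for general boundaries.

Theorem 1 follows from an a priori estimate, stated with the subsolution normalized to be $0$.

**Theorem 2.** *Fix $(M,J,g)$, $f$ satisfying (1.1), and $\varepsilon,A_0>0$. Let $\chi,Z,\psi$ be smooth with $C^2$ norms at most $A_0$, and suppose that*
$$\chi-\varepsilon g\in\mathcal U,\qquad F(\chi-\varepsilon g)\ge\psi+\varepsilon .\tag{1.5}$$
*Then every smooth admissible solution of $F(G[v])=\psi$, $v|_{\partial M}=0$, satisfies $\|v\|_{C^2(M)}\le C(M,J,g,f,\varepsilon,A_0)$.*

### 1.4 Method and credit

We bound the double normal derivative through a weak interior estimate and a one-sided third-derivative bound. This strategy is due to Krylov [K1, K2]; see also [ITW]. Our use of infinitesimal rotations and dilations is modelled on his quasiderivatives.

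The use of $u-\underline u$ as a barrier follows [GB]. The gradient term in the test function and the blow-up argument come from Hou–Ma–Wu [HMW], Dinew–Kołodziej [DK] and Székelyhidi [S]. Testing the real Hessian follows [CTW, CM]. Passing to a smaller cone in the blow-up is an idea from [Y4].

The main new step is Proposition 7. It uses a connection for which the distance to the boundary is affine, and a logarithmic weight built from the solution itself.

## 2. Preliminaries

In Sections 2–7, $v$ is as in Theorem 2 and $K=1+\max_M|\nabla v|$. A constant is *controlled* if it depends only on $(M,J,g,\varepsilon,A_0)$. The letter $C$ and the symbol $O(\cdot)$ refer to controlled constants. We identify symmetric tensors with endomorphisms and use the operator norm for them.

### 2.1 An adapted connection

Let $d$ be the distance to $\partial M$. Fix a small $\delta_1>0$ such that $d$ is smooth on $\{d\le2\delta_1\}$, and put $\nu=\nabla d$ there.

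Start with a connection preserving $g$ and $J$, for example $\nabla-\frac12J(\nabla J)$. Near the boundary, project it to $\operatorname{span}(\nu,J\nu)^\perp$ and declare $\nu,J\nu$ parallel. Glue this connection to the original one with a cutoff function. The result is a connection $D$ with
$$Dg=0,\quad DJ=0\quad\text{on }M,\qquad D\nu=0\quad\text{on the collar }\{d\le\delta_1\}.$$
Let $T$ and $R$ be its torsion and curvature. The Ricci identity is
$$D^2_{X,Y}-D^2_{Y,X}=R(X,Y)-D_{T(X,Y)}.\tag{2.1}$$
On the collar, $D^2d=0$ and $R(X,Y)\nu=0$. Hence $T$, $R$ and their covariant derivatives take values in $\nu^\perp$ there.

Write $[X_1,\dots,X_k]=D^kv(X_1,\dots,X_k)$, where $X_1$ is the derivative taken last. Let $S$ be the symmetric part of $D^2v$, so that $D^2v=S+O(K)$. Since $\nabla^2v-S$ is linear in $\nabla v$, after changing $Z$ we may write
$$G=G[v]=\chi+S+Z(\nabla v).$$
From $\operatorname{tr}G>0$ we get
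$$\operatorname{tr}S\ge-CK,\qquad |S|\le C\big(K+\max(\lambda_{\max}(S),0)\big).\tag{2.2}$$

### 2.2 The linearized operator

The tensor $a=F'(G)$ is positive definite and $J$-invariant. At each point write $a=\sum\sigma\otimes\sigma$, a sum over finitely many vectors $\sigma$. All unlabelled sums below run over these vectors. Define $b$ by $\langle b,X\rangle=a\cdot Z(X)$. For a function or tensor field $A$, set
$$LA=\sum D^2_{\sigma,\sigma}A+D_bA.$$
A subscript on a function denotes a directional derivative. Put
$$\mathcal F=1+\sum|\sigma|^2,\qquad V^2=\sum v_\sigma^2,\qquad E^2=\sum|S\sigma|^2,\qquad q=|\nabla v|^2 .$$
Then $|b|\le C\mathcal F$. On the collar, let $\Pi$ be the orthogonal projection onto $\nu^\perp$, and put
$$E_\Pi^2=\sum|\Pi S\sigma|^2,\qquad p=|\Pi\nabla v|^2.$$

**Lemma 3.** *We have $Lv\le-\varepsilon\mathcal F$ and $C^{-1}d\le v\le Cd$.*

*Proof.* Concavity and (1.5) give
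$$\psi+\varepsilon\le F(G)+a\cdot(\chi-\varepsilon g-G)=\psi-\varepsilon\sum|\sigma|^2-Lv.$$
Let $\tilde d$ be smooth, positive in the interior, and equal to $d$ near $\partial M$. Then $L(v-\tilde d/C)<0$ for large $C$, so $v\ge\tilde d/C$. Finally, since $\operatorname{tr}G[v]>0$, the function $v$ lies below the solution of the linear problem $\operatorname{tr}G[z]=0$, $z|_{\partial M}=0$. That solution satisfies $z\le Cd$. ∎

### 2.3 Test vector fields

Fix an interior point $x$, a unit vector $\xi\in T_xM$, and an endomorphism $P$ of $T_xM$. Define a vector field $\Xi$ near $x$ as follows: its value at $\exp^D_xY$ is the parallel transport of $\xi+PY$ along the radial $D$-geodesic. For a symmetric tensor field $A$, differentiation along these geodesics gives, at $x$,
$$L\big(A(\Xi,\Xi)\big)=\mathcal L_PA+2A(\xi,Pb),\tag{2.3}$$
where
$$\mathcal L_PA:=(LA)(\xi,\xi)+4\sum(D_\sigma A)(\xi,P\sigma)+2\sum A(P\sigma,P\sigma).$$

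## 3. Differentiating the equation

**Lemma 4.** *Let $|\xi|=1$ and $P_0Y=T(Y,\xi)$. On the collar, for every $r\in\mathbb R$,*
$$|(LDv)(\xi)|\le C(K\mathcal F+\mathcal F^{1/2}E_\Pi),\tag{3.1}$$
$$Lp\ge E_\Pi^2-CK^2\mathcal F,\tag{3.2}$$
$$\mathcal L_{P_0+rI}S\ge-4rS(\xi,b)-C\mathcal F|S\xi|-C(1+|r|)(K\mathcal F+\mathcal F^{1/2}E_\Pi)-2r^2\mathcal F^{1/2}E.\tag{3.3}$$
*On all of $M$,*
$$Lq\ge E^2-CK^2\mathcal F.\tag{3.4}$$
*Also on all of $M$, if $Q$ is skew and commutes with $J$, and $\mathcal Q^2=\sum|Q\sigma|^2$, then*
$$\mathcal L_{P_0+Q}S\ge-C(K+|S|)(\mathcal F+\mathcal F^{1/2}\mathcal Q)-C|Q|\,\mathcal Q\,(E+K\mathcal F^{1/2}).\tag{3.5}$$

*Proof.* We compute on the collar. The same computations hold on all of $M$ with $\Pi$ replaced by the identity.

Parallel transport is unitary, so it preserves $F$. Put $G'=D_\xi G$. Differentiating the equation once and twice along the $D$-geodesic in direction $\xi$ gives
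$$\sum[\xi,\sigma,\sigma]=-S(\xi,b)+O(K\mathcal F),\tag{3.6}$$
$$\sum[\xi,\xi,\sigma,\sigma]+[\xi,\xi,b]=-F''[G',G']+O\big(\mathcal F(K+|S\xi|)\big).\tag{3.7}$$
By (2.1), up to errors $O(K|X||Y||W|)$,
$$[X,Y,W]=[Y,X,W]-S(T(X,Y),W),\qquad [X,Y,W]=[X,W,Y]-S(X,T(Y,W)).\tag{3.8}$$

*First derivatives.* By (3.8),
$$[\sigma,\sigma,\xi]=[\xi,\sigma,\sigma]+O(|\sigma||\Pi S\sigma|+K|\sigma|^2).$$
Together with (3.6), this proves (3.1). Next,
$$Lp=2\sum|\Pi D_\sigma\nabla v|^2+2(LDv)(\Pi\nabla v),\qquad D_\sigma\nabla v=S\sigma+O(K|\sigma|).$$
So (3.2) follows from (3.1) and Young's inequality. The proof of (3.4) is the same.

*Second derivatives.* Put $t=T(\xi,\sigma)=-P_0\sigma$. Write $\approx$ for equality up to
$$O\big(|\sigma|^2(K+|S\xi|)+|\sigma||\Pi S\sigma|\big).$$
Four applications of (2.1) give
$$\begin{aligned}
[\xi,\xi,\sigma,\sigma]&\approx[\xi,\sigma,\xi,\sigma]-[\xi,t,\sigma],&\qquad [\xi,\sigma,\xi,\sigma]&\approx[\sigma,\xi,\xi,\sigma]-[t,\xi,\sigma],\\
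[\sigma,\xi,\xi,\sigma]&\approx[\sigma,\xi,\sigma,\xi]-[\sigma,\xi,t],& [\sigma,\xi,\sigma,\xi]&\approx[\sigma,\sigma,\xi,\xi]-[\sigma,t,\xi].
\end{aligned}$$
Indeed, each omitted second derivative of $v$ either has $\xi$ in one slot, or has $\sigma$ in one slot and a value of $R$ or $DT$ in the other. By (3.8),
$$[\sigma,\xi,t]\approx[\sigma,t,\xi]\approx(D_\sigma S)(\xi,t),\qquad [t,\xi,\sigma]\approx[\xi,t,\sigma]\approx[\xi,\sigma,t]\approx[\sigma,\xi,t]-S(t,t).$$
Therefore
$$[\xi,\xi,\sigma,\sigma]\approx[\sigma,\sigma,\xi,\xi]-4(D_\sigma S)(\xi,t)+2S(t,t).$$
Also $[\xi,\xi,b]=[b,\xi,\xi]+O(\mathcal F(K+|S\xi|))$ by (3.8). So (3.7) yields
$$\mathcal L_{P_0}S\ge-F''[G',G']-C\mathcal F(K+|S\xi|)-C\mathcal F^{1/2}E_\Pi.\tag{3.9}$$

For any endomorphism $P_1$,
$$\mathcal L_{P_0+P_1}S=\mathcal L_{P_0}S+4\sum\big\{(D_\sigma S)(\xi,P_1\sigma)+S(P_0\sigma,P_1\sigma)\big\}+2\sum S(P_1\sigma,P_1\sigma).\tag{3.10}$$
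By (3.8), up to $O(K|\sigma||Y|)$,
$$(D_\sigma S)(\xi,Y)+S(P_0\sigma,Y)=(D_\xi S)(\sigma,Y)+\tfrac12S(\sigma,T(\xi,Y))-\tfrac12S(\xi,T(\sigma,Y)).\tag{3.11}$$

*Dilations.* Take $P_1=rI$. The last term of (3.11) vanishes for $Y=\sigma$. Hence (3.6), (3.9)–(3.11) and $F''\le0$ give (3.3).

*Rotations.* Take $P_1=Q$ and put $G_s=(G+sG')(e^{sQ}\cdot,e^{sQ}\cdot)$. Unitary invariance gives $F(G_s)=F(G+sG')$. Differentiating twice at $s=0$ and using concavity, we get
$$F''[G',G']\le a\cdot\ddot G_0=\sum\big\{4G'(\sigma,Q\sigma)+2G(Q\sigma,Q\sigma)+2G(\sigma,Q^2\sigma)\big\}.$$
We have $G'=D_\xi S+O(K+|S|)$ and $G=S+O(K)$. So (3.9)–(3.11) give
$$\mathcal L_{P_0+Q}S\ge-2\sum G(\sigma,Q^2\sigma)-C(K+|S|)(\mathcal F+\mathcal F^{1/2}\mathcal Q)-CK\mathcal Q^2.$$
Finally, $|\sum G(\sigma,Q^2\sigma)|\le|Q|\mathcal Q(E+CK\mathcal F^{1/2})$ and $\mathcal Q\le|Q|\mathcal F^{1/2}$. This proves (3.5). ∎

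## 4. A maximum principle for the real Hessian

**Proposition 5.** *For $0\le t\le\delta_1$,*
$$\max_{\{d\ge t\}}|S|\le C\Big(K^2+\max_{\{d=t\}}|S|\Big),$$
*where $C$ is independent of $t$.*

*Proof.* Let $\bar v$ be a controlled upper bound for $v$. Set $\Psi(v)=-e^{N(\bar v-v)}$, with $N$ to be chosen. Then $\Psi'\ge N$ and $\Psi''=-N\Psi'$. In this proof $C$ is independent of $N$, while $C_N$ may depend on it.

Let $\Lambda$ be the maximum of $e^{-\Psi(v)}(S(\xi,\xi)+q)$ over unit vectors on $\{d\ge t\}$. Suppose it is attained at $(x,\xi)$. If $d(x)=t$, we are done by (2.2). Otherwise it suffices to show that $\mu:=\Lambda e^{\Psi(v(x))}\le C_NK^2$. We may assume $\mu\ge2K^2$.

The tensor $A=S+qg-\Lambda e^{\Psi(v)}g$ is nonpositive, and $A\xi=0$ at $x$. Thus, at $x$,
$$S\xi=(\mu-q)\xi,\qquad|S|\le C\mu,\qquad\sum\langle\xi,\sigma\rangle^2\le4E^2/\mu^2.\tag{4.1}$$
By (2.3), $\mathcal L_PA\le0$ for every $P$. Put
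$$\eta=K/\sqrt\mu\le1,\qquad \mathcal E=E/\sqrt\mu,\qquad \mathcal I=\mathcal F+V^2+\mathcal E^2.$$
Choose $P=P_0+Q$, where
$$\Theta Y=\langle\nabla v,Y\rangle\xi+\langle J\nabla v,Y\rangle J\xi,\qquad Q=-\tfrac12\Psi'(\Theta-\Theta^*).$$
The map $Q$ is skew and commutes with $J$. The $J$-invariance of $a$ and (4.1) give
$$\sum|\Theta\sigma|^2=2V^2,\qquad\sum|\Theta^*\sigma|^2=2q\sum\langle\xi,\sigma\rangle^2\le8\eta^2\mathcal E^2.$$
Hence $|Q|\le\Psi'K$ and $\mathcal Q\le\Psi'(V+2\eta\mathcal E)$.

We estimate the three parts of $\mathcal L_PA$. First, (3.5) gives
$$\mu^{-1}\mathcal L_PS\ge-C\mathcal F-C\Psi'V\mathcal F^{1/2}-C_N\eta\,\mathcal I.$$
Second, (3.4) and $|q_\sigma|\le2K(|S\sigma|+CK|\sigma|)$ give
$$\mu^{-1}\mathcal L_P(qg)\ge\mathcal E^2-C\eta^2\mathcal F-C(\eta\mathcal E+\eta^2\mathcal F^{1/2})(\mathcal F^{1/2}+\mathcal Q)\ge\mathcal E^2-C_N\eta\,\mathcal I.$$
Third,
$$\mu^{-1}\mathcal L_P(\Lambda e^\Psi g)=\Psi'Lv-N\Psi'V^2+\Big\{\Psi'^2V^2+4\Psi'\sum v_\sigma\langle\xi,P\sigma\rangle+2\sum|P\sigma|^2\Big\}.$$
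If $P$ is replaced by $-\frac12\Psi'\Theta$, the expression in braces equals $(1-2+1)\Psi'^2V^2=0$. The remaining part $P_0+\frac12\Psi'\Theta^*$ of $P$ changes it by at most $C\mathcal F+C\Psi'V\mathcal F^{1/2}+C_N\eta\,\mathcal I$.

Combining these estimates with Lemma 3, we obtain
$$0\ge\mathcal E^2+(\varepsilon\Psi'-C)\mathcal F+N\Psi'V^2-C\Psi'V\mathcal F^{1/2}-C_N\eta\,\mathcal I.$$
Use $CV\mathcal F^{1/2}\le\frac\varepsilon2\mathcal F+C'V^2$ and $\Psi'\ge N$. For a large controlled $N$, the right side is then at least $(1-C_N\eta)\mathcal I$. So $\eta\ge1/C_N$, which is the required bound on $\mu$. ∎

## 5. The estimate near the boundary

### 5.1 Tangential and mixed derivatives

**Lemma 6.** *Let $\beta\ge K^2$. Suppose that a $C^2$ function $z$ on the collar satisfies*
$$z\le\beta,\qquad z|_{\partial M}\le0,\qquad Lz\ge-\beta\mathcal F-E_\Pi^2.$$
*Then $z\le C\beta v$.*

*Proof.* Note that $p=0$ on $\partial M$. By (3.2) and Lemma 3, for large $C$ the function $z+p-C\beta v$ is nonpositive on $\{d=0\}\cup\{d=\delta_1\}$ and satisfies $L(z+p-C\beta v)>0$. The maximum principle applies. ∎

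Let $X$ be a fixed smooth section of $\nu^\perp$ on the collar. Since $D_\sigma X\perp\nu$, (3.1) gives
$$|L(Xv)|\le C(K\mathcal F+\mathcal F^{1/2}E_\Pi)\le CK^2\mathcal F+E_\Pi^2.$$
Lemma 6 gives $|Xv|\le CK^2v$. We apply this to finitely many fields spanning $\nu^\perp$ and take normal derivatives. We also use that $D$ preserves $\nu^\perp$ and that $v|_{\partial M}=0$. For $\tau,\tau'$ tangent to $\partial M$, we obtain
$$S(\tau,\tau')=0,\qquad2|S(\tau,\nu)|\le C_1K^2|\tau|,\tag{5.1}$$
with a controlled constant $C_1$, which we now fix.

### 5.2 The main estimate

Put
$$m(t)=\max_{\{d\ge t\}}|S|,\qquad m_\partial=\max_{\partial M}|S|.$$

**Proposition 7.** *There are controlled constants $\theta,\delta\in(0,1)$, with $\delta<\delta_1$, and $C_2$ with the following property. For $0<\rho\le c\le\delta$, set*
$$\gamma=\theta c^2,\qquad w=c+\gamma\log\frac{v+\rho}{(d+\rho)^2},\qquad w_0=w|_{\partial M}=c+\gamma\log\frac1\rho.$$
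*Then every unit vector $\xi$ on $\{d\le\delta\}$ satisfies*
$$S(\xi,\xi)\le\Lambda(v+ws^2)+C_1K^2|s|,\qquad s=\langle\xi,\nu\rangle,\tag{5.2}$$
*where*
$$\Lambda=C_2\,m(\delta)+\frac{m_\partial}{w_0}+C_\rho K^2\tag{5.3}$$
*and $C_\rho\ge1$ depends only on $\rho$ and controlled quantities.*

*Proof.* We will choose $N$ large, then $\theta$ small, then $\delta$ small. In this proof $C$ is independent of $N,\theta,\delta,c,\rho$.

Write $h=d+\rho$ and $k=v+\rho$. By Lemma 3, $C^{-1}h\le k\le Ch$. Given $N$ and $\theta$, take $\delta$ so small that on $\{d\le\delta\}$,
$$Nv\le\tfrac14,\qquad k\ge h^2,\qquad w^2\le\theta^2\gamma/k.\tag{5.4}$$
This is possible uniformly in $c$ and $\rho$, because $h\le2\delta$ and $kw^2/\gamma\le Ch(\theta^{-1}+\log^2(C/h))$. In particular,
$$w\ge c\ge\gamma,\qquad\gamma/w^2\le\theta.\tag{5.5}$$
For $0<\vartheta\le\rho$, put $\Phi=\vartheta+v-Nv^2$. Then $v/2<\Phi\le k$. Define
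$$\Lambda'=\max_{d\le\delta,\ |\xi|=1}\frac{S(\xi,\xi)+p+qs^2-C_1K^2|s|}{\Phi+ws^2}.$$
It suffices to prove $\Lambda'\le\Lambda$ with constants independent of $\vartheta$, and then let $\vartheta\to0$.

On $\partial M$, the quotient is at most $(m_\partial+K^2)/w_0$ by (5.1), and $w_0\ge\rho$. On $\{d=\delta\}$, it is at most $C\delta^{-1}(m(\delta)+K^2)$. So we may assume that the maximum is attained at $(x,\xi)$ with $0<d(x)<\delta$, and that $\Lambda'\ge K^2$. We show that then $\Lambda'\le C_\rho K^2$.

**Step 1: conditions at the maximum.** Set
$$B=pg+q\,\nu\otimes\nu,\qquad A=S+B-\Lambda'(\Phi g+w\,\nu\otimes\nu).$$
For all vectors $\zeta$ on $\{d\le\delta\}$ we have
$$A(\zeta,\zeta)\le C_1K^2|\langle\zeta,\nu\rangle||\zeta|,$$
with equality at $\xi$. On $T_xM$, the right side is Lipschitz near $\xi$ with constant $CK^2$. Hence $|A\xi|\le CK^2$, that is,
$$S\xi=\Lambda'(\Phi\xi+ws\nu)+O(K^2).\tag{5.6}$$

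With all quantities evaluated at $x$, choose
$$P=P_0+rI,\qquad r=\frac{\gamma s}{2wh}.$$
Then $|r|\le|s|/\rho$. Since $P_0$ takes values in $\nu^\perp$, the field $\Xi$ of Section 2.3 satisfies
$$\langle\Xi,\nu\rangle(\exp_x^DY)=s\Big(1+\frac{\gamma}{2wh}\langle Y,\nu\rangle\Big).$$
So $|\langle\Xi,\nu\rangle||\Xi|$ is smooth near $x$, even when $s=0$. Its first two derivatives at $x$ are bounded by $C_\rho$. The function $A(\Xi,\Xi)-C_1K^2|\langle\Xi,\nu\rangle||\Xi|$ has a maximum at $x$. By (2.3),
$$\mathcal L_PA\le C_\rho K^2\mathcal F.\tag{5.7}$$

**Step 2: the four parts of $\mathcal L_PA$.** Put
$$U^2=\sum d_\sigma^2,\qquad E_*^2=E_\Pi^2+s^2E^2.$$
By (5.4) and (5.5),
$$\Phi(1+r^2)+w|s|\le C(\delta+\theta)+C\theta\frac{\gamma s^2}{k}.\tag{5.8}$$

(i) Insert (5.6) into (3.3), and use $4rws=2\gamma s^2/h$ and (5.8). This gives
$$\mathcal L_PS\ge-\Lambda'\frac{2\gamma s^2}{h}\langle b,\nu\rangle-C\Lambda'\Big(\delta+\theta+\theta\frac{\gamma s^2}k\Big)\mathcal F-C_\rho(K^2\mathcal F+\mathcal F^{1/2}E_*).\tag{5.9}$$

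(ii) We have $|p_\sigma|+|sq_\sigma|\le CK(|\Pi S\sigma|+|s||S\sigma|+K|\sigma|)$ and $B\ge0$. So (3.2) and (3.4) give
$$\mathcal L_PB\ge E_*^2-C_\rho(K^2\mathcal F+K\mathcal F^{1/2}E_*).\tag{5.10}$$

(iii) By Lemma 3, $L\Phi\le-\frac\varepsilon2\mathcal F-2NV^2$. Hence
$$\mathcal L_P(\Phi g)\le-\frac\varepsilon2\mathcal F-2NV^2+(C+4|r|)V\mathcal F^{1/2}+C\Phi(1+r^2)\mathcal F.$$
Young's inequality and (5.5) give
$$4|r|V\mathcal F^{1/2}\le\frac{\gamma s^2V^2}{2k^2}+\frac{2\gamma k^2}{w^2h^2}\mathcal F\le\frac{\gamma s^2V^2}{2k^2}+C\theta\mathcal F.$$
Thus
$$\mathcal L_P(\Phi g)\le-\frac\varepsilon2\mathcal F+C\Big(\frac1N+\delta+\theta+\theta\frac{\gamma s^2}k\Big)\mathcal F+\frac{\gamma s^2V^2}{2k^2}.\tag{5.11}$$

(iv) Since $Ld=\langle b,\nu\rangle$ and $\langle P\sigma,\nu\rangle=rd_\sigma$,
$$\begin{aligned}\mathcal L_P(w\,\nu\otimes\nu)={}&\gamma s^2\Big(\frac{Lv}k-\frac{V^2}{k^2}-\frac{2\langle b,\nu\rangle}h+\frac{2U^2}{h^2}\Big)\\&+4\gamma rs\Big(\frac{\sum v_\sigma d_\sigma}k-\frac{2U^2}h\Big)+2wr^2U^2.\end{aligned}$$
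By (5.5), $0\le rs\le s^2/(2h)$ and $2wr^2\le\gamma s^2/h^2$. So the second line is at most $\gamma s^2\big(\frac{V^2}{2k^2}+\frac{3U^2}{h^2}\big)$. Therefore
$$\mathcal L_P(w\,\nu\otimes\nu)\le-\varepsilon\frac{\gamma s^2}k\mathcal F-\frac{\gamma s^2V^2}{2k^2}-\frac{2\gamma s^2}h\langle b,\nu\rangle+\frac{5\gamma s^2U^2}{h^2}.\tag{5.12}$$

To bound the last term, pair (5.6) with $\sigma$:
$$\Lambda'w|s||d_\sigma|\le(\Lambda'\Phi+CK^2)|\sigma|+|\Pi S\sigma|+|s||S\sigma|.$$
Square and sum, and use $\Phi\le Ch$, $h\ge\rho$ and (5.5). We get
$$\frac{\gamma s^2U^2}{h^2}\le C\theta\mathcal F+\frac{C_\rho}{\Lambda'^2}(K^4\mathcal F+E_*^2).\tag{5.13}$$

**Step 3: conclusion.** Insert (5.9)–(5.13) into (5.7). The terms containing $\langle b,\nu\rangle$ cancel exactly. This is why no sign condition on $Ld$, and hence no condition on the shape of the boundary, is needed. The terms containing $V^2$ also cancel. Using $\Lambda'\ge K^2$ and Young's inequality, we arrive at
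$$C_\rho K^2\mathcal F\ge\Big(\frac12-\frac{C_\rho}{\Lambda'}\Big)E_*^2+\Lambda'\Big(\frac\varepsilon2-C\big(N^{-1}+\theta+\delta\big)\Big)\mathcal F+\Lambda'(\varepsilon-C\theta)\frac{\gamma s^2}k\mathcal F.$$
Choose $N,\theta,\delta$ so that $C(N^{-1}+\theta+\delta)\le\varepsilon/4$ and (5.4) holds. Then either $\Lambda'\le2C_\rho$ or $\varepsilon\Lambda'/4\le C_\rho K^2$. ∎

## 6. The global Hessian bound

**Lemma 8.** *With $\Lambda$ as in (5.3), we have $m_\partial\le C\Lambda$, where $C$ is independent of $c$ and $\rho$.*

*Proof.* Let $\tau$ be a unit vector tangent to $\partial M$, and transport it parallel along the normal line. It stays orthogonal to $\nu$. So (5.2) gives $S(\tau,\tau)\le\Lambda v$ along this line, and both sides vanish on $\partial M$. Hence, on $\partial M$,
$$[\nu,\tau,\tau]\le\Lambda v_\nu\le C\Lambda.$$
By (3.8),
$$[\tau,\tau,\nu]=[\nu,\tau,\tau]-2S(\tau,T(\tau,\nu))+O(K).$$
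The middle term vanishes by (5.1), since $T(\tau,\nu)$ is tangential. As $D\nu=0$ and $\Lambda\ge K^2$, it follows that $D^2(v_\nu)(\tau,\tau)\le C\Lambda$.

On $\partial M$ we have $0\le v_\nu\le C$, and the tangential gradient of $v_\nu$ is $O(K^2)$ by (5.1). The connection $D$ restricts to a connection on $\partial M$. Thus, in a fixed finite atlas of $\partial M$, the coordinate Hessian of $v_\nu|_{\partial M}$ is bounded above by $C\Lambda$.

Fix $x_0\in\partial M$, with coordinates $y$ centred at $x_0$. On a ball of fixed radius, $v_\nu|_{\partial M}$ lies below its first-order Taylor polynomial plus $C\Lambda|y|^2$. Glue this majorant to the constant $\max_{\partial M}v_\nu$ with a cutoff function, and extend it constantly along normal lines. We obtain a function $\omega$ on the collar with
$$\omega\ge v_\nu\ \text{ on }\partial M,\qquad\omega(x_0)=v_\nu(x_0),\qquad\omega_\nu=0,\qquad\|\omega\|_{C^2}\le C\Lambda.$$
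By (3.1), Lemma 6 applies to $z=v_\nu-\omega$ with $\beta=C\Lambda$. So $z\le C\Lambda v$, with equality at $x_0$. Taking the normal derivative gives $S(\nu,\nu)(x_0)\le C\Lambda$.

On $\partial M$ we also have $S(\nu,\nu)=\operatorname{tr}S\ge-CK$. Together with (5.1), this proves the lemma. ∎

**Proposition 9.** *We have $\max_M|\nabla^2v|\le CK^2$.*

*Proof.* On $\{d=c\}$ we have $v\le Cc$ and $w\le c+c^2\log(C/c)\le Cc$. So (5.2) and (2.2) give $|S|\le C(c\Lambda+K^2)$ there. By Proposition 5,
$$m(\delta)\le m(c)\le C(c\Lambda+K^2).$$
Insert this and Lemma 8 into (5.3):
$$\Lambda\le C_3\Big(c+\frac1{w_0}\Big)\Lambda+C_\rho'K^2,$$
where $C_3$ is independent of $c$ and $\rho$.

First fix $c\le\delta$ with $C_3c\le\frac14$. Then fix $\rho\le c$ so small that $w_0=c+\theta c^2\log(1/\rho)\ge4C_3$. Both choices are controlled, so $\Lambda\le CK^2$. Lemma 8 and Proposition 5 with $t=0$ complete the proof. ∎

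## 7. The gradient bound: proof of Theorem 2

We use the following result.

**Liouville theorem** (Székelyhidi [S, Definition 15 and Theorem 20]). *Let $\Gamma'\subsetneq\mathbb R^n$ be an open symmetric convex cone containing $\Gamma_n$. Let $z:\mathbb C^n\to\mathbb R$ be bounded and Lipschitz. Suppose that for every $C^2$ function $\phi$,*

* *$\lambda(\phi_{i\bar j})\in\overline{\Gamma'}$ at each local maximum of $z-\phi$, and*
* *$\lambda(\phi_{i\bar j})\notin\Gamma'$ at each local minimum of $z-\phi$.*

*Then $z$ is constant.*

Define
$$\mathcal R=\{\mu\in\overline\Gamma:\ f(\lambda+t\mu)\ge f(\lambda)\text{ for all }\lambda\in\Gamma,\ t\ge0\}.$$
This is a symmetric convex cone containing $\Gamma_n$. Let $\Gamma'\subset\Gamma$ be its interior.

**Claim.** *Suppose that $\lambda_j\in\Gamma$, $t_j\to\infty$ and $\lambda_j/t_j\to\mu$. Suppose also that $-A_0\le f(\lambda_j)<f(A_0\mathbf 1)$, where $\mathbf 1=(1,\dots,1)$. Then $\mu\in\partial\Gamma'$.*

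To see this, let $\lambda\in\Gamma$ and $t\ge0$. For large $j$, concavity gives
$$f\big((1-t/t_j)\lambda+(t/t_j)\lambda_j\big)\ge(1-t/t_j)f(\lambda)-A_0t/t_j.$$
Letting $j\to\infty$ shows that $\mu\in\mathcal R$. If $\mu\in\Gamma'$, then $\lambda_j-A_0\mathbf 1\in\mathcal R$ for large $j$. This gives $f(\lambda_j)\ge f(A_0\mathbf 1)$, a contradiction. The claim is proved.

By Lemma 3 and Proposition 9, it remains to bound $K$. Suppose that there are data and solutions $v_j$ as in Theorem 2 with $K_j\to\infty$. Let $x_j$ be a maximum point of $|\nabla v_j|$.

These points stay away from the boundary. Indeed, $|\nabla v_j|\le C$ on $\partial M$, so Proposition 9 gives $d(x_j)\ge1/(CK_j)$ for large $j$. Follow the geodesic from $x_j$ in the direction $\nabla v_j$ for length $c_1/K_j<d(x_j)$, where $c_1$ is small and controlled. By Proposition 9, $v_j$ increases by at least $c_1/4$. Since $0\le v_j\le Cd$, we get $d(x_j)\ge c_1/(8C)$.

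Identify $T_{x_j}M$ unitarily with $\mathbb C^n$, and set $z_j(y)=v_j(\exp_{x_j}(y/K_j))$. These functions are uniformly bounded in $C^2$ on balls exhausting $\mathbb C^n$. A subsequence converges in $C^1_{\rm loc}$ to a bounded Lipschitz function $z$ with $|\nabla z(0)|=1$.

In normal coordinates, $K_j^{-2}G[v_j]$ differs from the Euclidean Hessian $\partial^2z_j$ by $o(1)$, locally uniformly in $y$. By (1.5), $-A_0\le\psi_j<f(A_0\mathbf 1)$. So the claim applies: for bounded $y_j$, every limit point $H$ of $\partial^2z_j(y_j)$ satisfies $\lambda(H)\in\partial\Gamma'$.

Suppose that $z-\phi$ has a local maximum at $y_0$. Adding $|y-y_0|^4$ to $\phi$, we may assume that it is strict. Then $z_j-\phi$ has local maxima at points $y_j\to y_0$. Hence $\partial^2\phi(y_0)\ge H$ for some such $H$, and $\lambda(\partial^2\phi(y_0))\in\overline{\Gamma'}$. At a local minimum we similarly get $\partial^2\phi(y_0)\le H$, so $\lambda(\partial^2\phi(y_0))\notin\Gamma'$.

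By the Liouville theorem $z$ is constant, which contradicts $|\nabla z(0)|=1$. This proves Theorem 2. ∎

## 8. Proof of Theorem 1

**Strict subsolutions.** Let $\underline L$ be the linearization of $F(G[\cdot])$ at $\underline u$. It is uniformly elliptic, has $C^\alpha$ coefficients, and has no zeroth-order term. Solve $\underline Lz=1$, $z|_{\partial M}=0$, in $C^{2,\alpha}$. For small $t>0$, the function $\underline u'=\underline u+tz$ is admissible and $F(G[\underline u'])=F(G[\underline u])+t+O(t^2)$. So for suitable $t,\varepsilon>0$,
$$G[\underline u']-2\varepsilon g\in\mathcal U,\qquad F(G[\underline u']-2\varepsilon g)\ge F(G[\underline u])+2\varepsilon.\tag{8.1}$$
If $\underline u$ is smooth, so is $\underline u'$.

Extend $\varphi$ to $\tilde\varphi\in C^{3,1}(M)$, smoothly if $\varphi$ is smooth. The function $\underline u'-\tilde\varphi$ vanishes on $\partial M$, so it is a $C^2$ limit of smooth functions vanishing on $\partial M$. Hence there is $\hat u\in C^{3,1}(M)$, smooth if $\varphi$ is, with
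$$\hat u|_{\partial M}=\varphi,\qquad G[\hat u]-\varepsilon g\in\mathcal U,\qquad F(G[\hat u]-\varepsilon g)\ge\psi+2\varepsilon.\tag{8.2}$$
The choices of $\hat u$ and $\varepsilon$ do not depend on $\psi$.

**Existence in (a).** Consider the equations
$$F(G[u_t])=\psi_t:=(1-t)F(G[\hat u])+t\psi,\qquad u_t|_{\partial M}=\varphi,\qquad 0\le t\le1.$$
At $t=0$ the solution is $\hat u$. By the implicit function theorem and elliptic regularity, the set of $t$ for which a smooth admissible solution exists is open.

Apply the construction (8.1) to $\hat u$. This gives a smooth $\hat u'$ that is a uniformly strict subsolution for all $\psi_t$. Theorem 2, applied to $u_t-\hat u'$ with $G[\hat u']$ in place of $\chi$, bounds $u_t$ in $C^2(M)$.

Since $\psi_t\ge\inf\psi>f_\partial$, the eigenvalues $\lambda(G[u_t])$ stay in a compact subset of $\Gamma$. The equations are therefore uniformly elliptic and concave in the real Hessian. The global Evans–Krylov estimate and Schauder theory [GT, Chapters 6 and 17] give uniform bounds of all orders. So the set of such $t$ is closed, and we obtain a solution $u=u_1$. Theorem 2 applied to $u-\hat u$ gives the stated bound.

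**Existence in (b).** Choose smooth $\hat u_j\to\hat u$ in $C^3$, bounded in $C^4$. Choose smooth $\psi_j>\psi$ converging uniformly to $\psi$, bounded in $C^2$. By (8.2), for large $j$ the pair $(G[\hat u_j],\psi_j)$ satisfies (1.5) with $\varepsilon/2$ in place of $\varepsilon$.

Part (a) gives solutions $u_j$ with right side $\psi_j$ and boundary values $\hat u_j|_{\partial M}$. By Theorem 2 they are bounded in $C^2(M)$. A subsequence converges in $C^1$ to some $u\in C^{1,1}(M)$ with boundary values $\varphi$.

Let $x$ be an interior point at which $u$ is twice differentiable. Almost every point is of this kind. Let $\phi$ be the second-order Taylor polynomial of $u$ in coordinates $y$ centred at $x$, and put $\phi^\pm=\phi\pm t|y|^2$ for $t>0$. There are points $x_j^\pm\to x$ at which $u_j-\phi^+$ has a local maximum and $u_j-\phi^-$ has a local minimum, respectively. Thus
$$G[\phi^+](x_j^+)\ge G[u_j](x_j^+),\qquad G[\phi^-](x_j^-)\le G[u_j](x_j^-).$$
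Letting $j\to\infty$ and then $t\to0$ in the first inequality gives $G[u](x)\in\overline{\mathcal U}$ and $F(G[u](x))\ge\psi(x)$.

Suppose that $F(G[u](x))>\psi(x)$. Since $\psi\ge f_\partial$, this forces $G[u](x)\in\mathcal U$. For small $t$ and large $j$ we then have $F(G[\phi^-](x_j^-))>\psi_j(x_j^-)$. This contradicts the second inequality. So $F(G[u](x))=\psi(x)$.

**Uniqueness.** Let $u_1,u_2$ be two solutions, in either case. Put $u^t=(1-t)u_1+t\hat u$ for $0<t<1$. By concavity and (8.2), almost everywhere
$$G[u^t]-t\varepsilon g\in\mathcal U,\qquad F(G[u^t]-t\varepsilon g)\ge\psi+2t\varepsilon.$$
Suppose that the $C^{1,1}$ function $u^t-u_2$ has a positive maximum, necessarily at an interior point. Bony's maximum principle [B] gives points, outside any prescribed null set, at which its gradient is arbitrarily small and its Hessian is at most an arbitrarily small multiple of $g$. At such a point $G[u_2]\ge G[u^t]-t\varepsilon g$. This gives $\psi\ge\psi+2t\varepsilon$, which is absurd.

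So $u^t\le u_2$. Letting $t\to0$ and exchanging $u_1,u_2$ gives $u_1=u_2$. ∎

## 9. The Riemannian case

**Theorem 10.** *Theorems 1 and 2 hold on a compact connected Riemannian $n$-manifold, $n\ge2$, with smooth nonempty boundary, where $\lambda(G)$ now denotes the $n$ eigenvalues of $G$.*

*Proof.* The proof needs three changes.

1. In Sections 2 and 3, take $D$ to be a metric connection with $D\nu=0$ on the collar. Since $F$ is orthogonally invariant, (3.5) holds for every skew $Q$.
2. In Proposition 5, take $\Theta Y=\langle\nabla v,Y\rangle\xi$. Then $\sum|\Theta\sigma|^2=V^2$ and $\sum|\Theta^*\sigma|^2\le4\eta^2\mathcal E^2$. The main term in braces becomes $(1-2+\frac12)\Psi'^2V^2\le0$.
3. In Section 7, regard the rescaled functions $z_j$ as functions on $\mathbb C^n$ that depend only on the real parts of the variables. Their complex Hessians are $\frac14\partial^2z_j$, so the same limit argument and Liouville theorem apply.

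No other step uses $J$. ∎

## References

[B] J.-M. Bony, Principe du maximum dans les espaces de Sobolev, *C. R. Acad. Sci. Paris* 265 (1967).

[C] J. Chu, $C^{1,1}$ regularity of degenerate complex Monge–Ampère equations and some applications, arXiv:1807.06201.

[CHZ] J. Chu, L. Huang, J. Zhang, Fully non-linear elliptic equations on compact almost Hermitian manifolds, arXiv:2109.12566.

[CM] J. Chu, N. McCleerey, Fully non-linear degenerate elliptic equations in complex geometry, arXiv:2010.03431.

[CNS] L. Caffarelli, L. Nirenberg, J. Spruck, The Dirichlet problem for nonlinear second order elliptic equations III, *Acta Math.* 155 (1985).

[CP] T. Collins, S. Picard, The Dirichlet problem for the $k$-Hessian equation on a complex manifold, *Amer. J. Math.* 144 (2022).

[CTW] J. Chu, V. Tosatti, B. Weinkove, On the $C^{1,1}$ regularity of geodesics in the space of Kähler metrics, *Ann. PDE* 3 (2017).

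[DK] S. Dinew, S. Kołodziej, Liouville and Calabi–Yau type theorems for complex Hessian equations, *Amer. J. Math.* 139 (2017).

[GB] B. Guan, The Dirichlet problem for Monge–Ampère equations in non-convex domains and spacelike hypersurfaces of constant Gauss curvature, *Trans. Amer. Math. Soc.* 350 (1998).

[GP] P. Guan, The extremal function associated to intrinsic norms, *Ann. of Math.* 156 (2002).

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

[HMW] Z. Hou, X.-N. Ma, D. Wu, A second order estimate for complex Hessian equations on a compact Kähler manifold, *Math. Res. Lett.* 17 (2010).

[HZ] L. Huang, J. Zhang, Fully nonlinear elliptic equations with gradient terms on compact almost Hermitian manifolds, arXiv:2112.02919.

[ITW] N. Ivochkina, N. Trudinger, X.-J. Wang, The Dirichlet problem for degenerate Hessian equations, *Comm. Partial Differential Equations* 29 (2004).

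[K1] N. V. Krylov, Smoothness of the payoff function for a controllable diffusion process in a domain, *Math. USSR-Izv.* 34 (1990).

[K2] N. V. Krylov, Weak interior second order derivative estimates for degenerate nonlinear elliptic equations, *Differential Integral Equations* 7 (1994); On the general notion of fully nonlinear second-order elliptic equations, *Trans. Amer. Math. Soc.* 347 (1995).

[S] G. Székelyhidi, Fully non-linear elliptic equations on compact Hermitian manifolds, *J. Differential Geom.* 109 (2018).

[Y1] R. Yuan, Regularity of fully non-linear elliptic equations on Hermitian manifolds. II, arXiv:2001.09238.

[Y2] R. Yuan, Regularity of fully non-linear elliptic equations on Hermitian manifolds. III, arXiv:2106.14837.

[Y3] R. Yuan, On the regularity of Dirichlet problem for fully non-linear elliptic equations on Hermitian manifolds, arXiv:2203.04898.

[Y4] R. Yuan, Fully non-linear elliptic equations on complex manifolds, arXiv:2404.12350.

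[Y5] R. Yuan, The Dirichlet problem for degenerate fully nonlinear elliptic equations on Riemannian manifolds, arXiv:2203.16436.

[Y6] R. Yuan, On a continuity method for Dirichlet problem of Hessian equations, arXiv:2606.12193.
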